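\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aa}{\text{\sl\AA}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zc}{\check Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Y}{\mathsf Y}
\newcommand{\ap}{\mathbin\flat}
\newcommand{\bu}{\bullet}

\begin{document}

\title[The \AA rhus integral of compact 3-manifolds]
{The \AA rhus integral of arbitrary compact 3-manifolds:
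Invariance and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the \AA rhus integral to all compact connected oriented
3-manifolds, with no condition on the homology or the boundary. We prove
that the extension is universal among rational finite type invariants,
both in the sense of Ohtsuki and Cochran--Melvin and in the sense of
Goussarov and Habiro. The variables in which the Gaussian is flat are left
unintegrated, and the result is taken modulo formal changes of variables.
For closed manifolds this computes the graded quotients of both
filtrations, and shows that Garoufalidis' upper bound by the brane
relation is sharp. The invariant also determines the $Y_k$-equivalence
class of a manifold up to finite ambiguity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bar-Natan, Garoufalidis, Rozansky and Thurston proved in~\cite{A2} that the
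formal Gaussian integral of the Kontsevich integral of a surgery link is an
invariant $\Aa$ of rational homology spheres, and that on integer homology
spheres it is a universal Ohtsuki invariant. When the first Betti number is
positive the Gaussian is degenerate and their integral does not exist. In
this paper we remove the homological hypotheses from both of their theorems,
and we allow boundary. Our extension is the composition
\[
  \Aa:\ \{\text{presentations of }M\}
  \xrightarrow{\ \Zc\ }\cG(V)
  \xrightarrow{\ I_N\ }\cG(U)
  \longrightarrow\cG(U)/\exp\fh .
\]
Its ingredients are the following.
\begin{itemize}
\item $M$ is a compact connected oriented 3-manifold, \emph{marked} by a
  parametrization of its boundary and an identification of $H_1(M;\ZZ)$
  with a fixed group. It is presented by a tangle
  (section~\ref{ss:pres}).
\item $\Zc$ is the normalized Kontsevich integral of the tangle. It lies in
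  the set $\cG(V)$ of group-like diagrammatic Gaussians on a space $V$ with
  one coordinate for each strand.
\item $I_N$ integrates over a maximal space $N$ of surgery variables on
  which the linking form is non-degenerate. What is left is a Gaussian on
  $U=H^1(M;\QQ)$, a series of diagrams with legs colored by $H_1(M;\QQ)$.
\item $\exp\fh$ is an explicit prounipotent group (section~\ref{ss:frames}).
  For closed $M$ its orbits are those of the formal changes of variables,
  acting on densities. Each boundary component contributes conjugations.
\end{itemize}

Section~\ref{s:calc} develops the calculus that we need, and
section~\ref{s:inv} uses it to prove our first result.

\begin{theorem}\label{t:inv}
The orbit $\Aa(M)\in\cG(U)/\exp\fh$ is an invariant of the marked manifold
$M$. For a rational homology sphere it is the \AA rhus integral.
\end{theorem}

There are two standard theories of finite type invariants for general
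3-manifolds. One is Ohtsuki's~\cite{Oh1}, as extended by Cochran and
Melvin~\cite{CM}; we label it $O$. The other is that of Goussarov and
Habiro~\cite{Go,Ha}; we label it $Y$. They agree up to reindexing on homology
spheres, but not in general. Our main result is that $\Aa$ is universal for
both. The terms in it are defined in section~\ref{ss:what}.

\begin{theorem}\label{t:univ}
Let $M$ be any marked manifold. In each of the two theories, the
$\QQ$-valued invariants of type $\le n$ on the surgery class of $M$ are
exactly the functions $\varphi\circ\Aa$, where $\varphi$ is an invariant
polynomial of weight $\le n$. The polynomial $\varphi$ is unique. Weight
counts internal edges in the $O$ theory and trivalent vertices in the $Y$
theory.
\end{theorem}

For closed manifolds this takes a concrete form. Let $\cP$ be the space of
strutless diagrams colored by $H_1(M;\QQ)$, and let $\cP^O\subset\cP$ be
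spanned by those with no tripod component. For $\xi\in H^1(M;\QQ)$ and a
strutless diagram $D$ with one extra leg $*$, let $\partial_\xi\cdot D$ be the
sum of all ways of gluing $*$ to another leg, weighted by the value of $\xi$
on the color of that leg. Let $\tau\in\Lambda^3H_1(M;\QQ)$ be the tripod part
of $\log\Aa(M)$. Up to sign it is the triple cup product
(\cite{Tu}, \cite[Appendix~B]{Ma2}), though we will not use this.

\begin{corollary}\label{c:closed}
For a closed marked manifold $M$, the rational graded quotients of the two
filtrations are
\[
  \operatorname{gr}^Y_n\cong
  \bigl(\cP/\langle\partial_\xi\cdot D\rangle\bigr)_{n\text{ vertices}},
  \qquad
  \operatorname{gr}^O_n\cong
  \bigl(\cP^O/\langle e^{-\tau}\partial_\xi\cdot(De^{\tau})\rangle
  \bigr)_{n\text{ internal edges}}.
\]
In the second formula $D$ has no tripod component, except possibly the one
containing $*$.
\end{corollary}

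If $H_1(M;\QQ)=0$ there are no legs, a diagram with $2m$ vertices has $3m$
edges, and we recover the universality theorem of~\cite{A2}. In general an
orbit carries more information than its polynomial invariants, and
section~\ref{s:odds} shows how much.

\begin{theorem}\label{t:finite}
$\Aa$ modulo diagrams with more than $n$ vertices is an invariant of
$Y_{n+1}$-equivalence. It is finite-to-one on the $Y_{n+1}$-equivalence
classes contained in the $Y$-class of any marked manifold.
\end{theorem}

Universality was previously known for integer homology
spheres~\cite{Le,A2}, for rational homology spheres~\cite{Ga,Mo}, and, in the
$Y$ theory, for Lagrangian cobordisms~\cite{CHM} and homology cylinders over
closed surfaces~\cite{HM}. The LMO invariant~\cite{LMO} is defined for all
closed manifolds but carries no information when $b_1>3$
(see~\cite[\S1]{CM}). For closed manifolds with $b_1>0$ the closest work is
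that of Garoufalidis~\cite{Ga}. He found the relation
$\partial_\xi\cdot D=0$, which he called the brane relation, and proved that
the first space in corollary~\ref{c:closed} surjects onto
$\operatorname{gr}^Y_n$. He left the question of lower bounds open. Cochran
and Melvin~\cite{CM} proved that $\operatorname{gr}^O_n$ is finitely
generated, bounded it by diagrams, and found non-trivial invariants. We know
of no earlier universal invariant, in either theory, for a class of closed
manifolds with $b_1>0$.

Our equivalence relation is a diagrammatic counterpart of the one that
Cattaneo and Mn\"ev~\cite{CaM} found on the effective Chern--Simons action.
Ohtsuki~\cite{Oh2} constructed perturbative invariants for $b_1=1$ by other
means. Our proofs rest on the LMO functor of Cheptea, Habiro and
Massuyeau~\cite{CHM} and on the description of homology cylinders
in~\cite{HM}. Other borrowed ideas are credited where they appear.

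\section{Diagrammatic calculus with degenerate Gaussians}\label{s:calc}

\subsection{Diagrams and operators.}
All coefficients are rational. Let $V$ be a finite-dimensional vector space.
A \emph{diagram on $V$} is a uni-trivalent diagram with legs colored by $V^*$,
modulo $AS$, $IHX$ and linearity in the colors. Its \emph{degree} is its
number of trivalent vertices. An \emph{internal edge} joins two trivalent
vertices. We write $x\frown y$ for a strut and $\Y(x,y,z)$ for a tripod. A
diagram containing a tadpole, that is, an edge from a vertex to itself,
vanishes by $AS$. Let $\cP(V)$ be the degree-completed span of the strutless
diagrams, and $\fp(V)$ that of the connected ones. Subscripts denote degrees.

An \emph{operator} may also have legs $\partial_v$, with $v\in V$. As
in~\cite[\S2]{A2}, $A\ap G$ is the sum of all ways of gluing the
$\partial$-legs of $A$ to legs of $G$. The composite of two operators is the
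sum of all ways of gluing some $\partial$-legs of the first to ordinary legs
of the second. The connected strutless operators form a graded Lie algebra
$\fl=\fl(V)$, and $\exp\fl$ is the group of group-like
operators~\cite[\S8]{CHM}. The multiplication operators form an abelian
subalgebra $\fp\subset\fl$.

A \emph{starred} diagram or operator has one more leg, marked $*$. The
component containing $*$ is allowed to be a strut. If $\rho$ and $D$ are
starred, $\rho\cdot D$ means: compose $\rho$ with $D$ (or apply it to $D$),
and join the two stars.

Fix a symmetric bilinear form $\Lambda$ on $V$, and let
$Q=\sum\Lambda_{xy}\,x\frown y$. The set of \emph{Gaussians} is
\[ \cG(V)=\{e^{Q/2+W}: W\in\fp(V)\}. \]
We often identify a Gaussian with $W$. If $D$ is a connected operator,
starred or not, then
\begin{equation}\label{e:sigma}
  D\ap G=\sigma_G(D)\,G\qquad(G=e^{Q/2+W}),
\end{equation}
where $\sigma_G(D)$ is obtained by gluing the $\partial$-legs of $D$ to copies
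of the components of $Q/2+W$. So $\sigma_G(D)$ is connected. The map
$\sigma_G$ does not lower the degree, and its degree-preserving part depends
only on $Q$. It follows that $\exp\fl$ acts on $\cG(V)$, that the action is
polynomial in each degree, and that it changes $W_1$ by translations.

\subsection{Frames and homotopies.}\label{ss:frames}
\begin{definition}
A \emph{frame} consists of $(V,\Lambda)$, a subspace $S\subset V$, a basis
$(x_e)_{e\in E}$ of the annihilator of $S$, and a partition of $E$ into
blocks $E_1,\dots,E_r$. Choose vectors $e\in V$ dual to the $x_e$. The
\emph{constraints} are the starred operators
\[
  \partial_s=*\frown\partial_s\quad(s\in S),\qquad
  \mu_j=\sum_{e\in E_j}\Y(*,x_e,\partial_e)\quad(1\le j\le r).
\]
A connected starred operator $D$ is \emph{allowed} for the constraint $\rho$
unless $\rho=\partial_s$ and $D$ is a strut. Let $\fh\subset\fl$ be the closed
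span of all $\rho\cdot D$ with $D$ allowed.
\end{definition}

Thus $\partial_s\cdot D$ acts as the divergence of a vector field times a
density, and $\mu_j\cdot D$ acts by conjugating all the variables of $E_j$ at
once. Since tadpoles vanish, for $x\in V^*$ and $s\in S$ we have
\begin{equation}\label{e:tad}
  \Y(*,x,\partial_s)\cdot D=\pm\,\partial_s\cdot D',
\end{equation}
where $D'$ is $D$ with an $x$-leg attached next to the star. In particular
$\fh$ does not depend on the choice of the vectors $e$. We will also use that
attaching the star next to each leg of a diagram in turn gives zero, by $AS$
and $IHX$. In terms of dual bases of $V^*$ and $V$,
\begin{equation}\label{e:total}
  \sum_x\Y(*,x,\partial_x)\cdot F=0
  \qquad\text{for every starred diagram }F.
\end{equation}

A \emph{homotopy} is a path $G_t$ in $\cG(V)$, polynomial in $t$ in each
degree, such that
\begin{equation}\label{e:hom}
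  \dot G_t=\sum_\rho\rho\cdot(D_{\rho,t}\,G_t).
\end{equation}
Here the $D_{\rho,t}$ are allowed, have no $\partial$-legs, and are polynomial
in $t$ in each degree. Comparing two densities along such a path is Moser's
device.

\begin{lemma}\label{l:lie}
$\fh$ is a graded Lie subalgebra of $\fl$. Two Gaussians lie in the same
orbit of $\exp\fh$ if and only if they are homotopic.
\end{lemma}

\begin{proof}
Label the stars by indices, a repeated index meaning a joined pair. Then
\begin{align*}
  [\rho^aD_a,\rho'^bD'_b]
  ={}&\rho^a\bigl([D_a,\rho'^b]D'_b\bigr)
   -\rho'^b\bigl([D'_b,\rho^a]D_a\bigr)\\
  &+\rho'^b\bigl(\rho^a[D_a,D'_b]\bigr)+[\rho^a,\rho'^b]D_aD'_b .
\end{align*}
The operators in parentheses are connected. Each contains both $D$ and $D'$,
so it is allowed. The commutator $[\rho^a,\rho'^b]$ vanishes unless
$\rho=\rho'=\mu_j$. In that case, by $IHX$, it is $\pm\mu_j$ joined to a new
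vertex whose other two legs are $a$ and $b$. So all four terms lie in $\fh$.

Equation~\eqref{e:hom} reads $\dot G_t=A_t\ap G_t$ with $A_t\in\fh$. Iterated
integration solves $\dot g_t=A_tg_t$, $g_0=1$ in $\exp\fh$, and then
$G_1=g_1\ap G_0$. Conversely, if $A\in\fh$ then $\exp(tA)\ap G$ is a homotopy
by~\eqref{e:sigma}.
\end{proof}

\subsection{Partial integration.}
Let $N\subset V$ be a subspace on which $\Lambda$ is non-degenerate. Split
$V=N^\perp\oplus N$ and $Q=Q'+Q_N$. Let
$\Delta=\sum\Lambda^{ab}\,\partial_a\frown\partial_b$, where $a,b$ run over a
basis of $N$ and $(\Lambda^{ab})$ is the inverse matrix of $\Lambda|_N$. The
formal Gaussian integral over $N$ is
\[
  I_N(Pe^{Q/2})=\bigl(e^{-\Delta/2}\ap P\bigr)\big|_{N^\perp}\;e^{Q'/2}.
\]
It takes Gaussians to Gaussians on $N^\perp\cong V/N$. It satisfies Fubini's
theorem and kills $\partial_a$-derivatives for $a\in N$~\cite[\S2]{A2}. For a
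connected starred diagram $D$ we have $I_N(DG)=D'\,I_N(G)$, where $D'$ is
connected and has no term of degree lower than that of $D$.

Put $U=S^\perp$ and $K=S\cap U$. A frame is \emph{transverse} if
$K\subset\ker\Lambda$. Then $V=U\oplus N$, orthogonally, for every complement
$N$ of $K$ in $S$. The \emph{reduced frame} is $(U,\Lambda|_U,K)$, with the
restrictions of the $x_e$. Let $\iota:\cG(U)\to\cG(V)$ be the map that pulls
$W$ back by the projection along $N$.

\begin{proposition}\label{p:red}
For a transverse frame, $I_N$ and $\iota$ induce mutually inverse bijections
between $\cG(V)/\exp\fh$ and $\cG(U)/\exp\fh$. These bijections do not depend
on $N$.
\end{proposition}

\begin{proof}
Choose the vectors $e$ in $U$. Then the $\mu_j$, and the $\partial_k$ with
$k\in K$, involve only the variables of $U$. So they commute with $I_N$ and
$\iota$. The constraints $\partial_a$ with $a\in N$ are killed by $I_N$. Hence
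both maps take homotopies to homotopies. Clearly $I_N\iota$ is the identity.

To join $\iota I_NG$ to $G=Pe^{Q/2}$, put $R_t=e^{-(1-t^2)\Delta/2}\ap P$ and
\[ G_t(u,n)=R_t(u,tn)\,e^{Q/2}\qquad(u\in U,\ n\in N). \]
These are Gaussians, with $G_0=\iota I_NG$ and $G_1=G$. Writing $n^b$ for the
coordinates on $N$, we have
\begin{align*}
  \dot G_t
  &=\Bigl(t\,(\Delta\ap R_t)(u,tn)
     +\sum_b n^b(\partial_bR_t)(u,tn)\Bigr)e^{Q/2}\\
  &=\sum_{a,b}\Lambda^{ab}\,\partial_a\cdot
     \bigl((\partial_bR_t)(u,tn)\,e^{Q/2}\bigr).
\end{align*}
Since $R_t$ is the exponential of a connected strutless series, this has the
form~\eqref{e:hom}.

Any other complement $N'$ is the graph of a linear map $\psi:N\to K$. Let
$G^t(u,n)=G(u+t\psi(n),n)$. This substitution preserves $Q$, and
$I_{N'}G=I_NG^1$. We have
\[
  \frac{d}{dt}I_NG^t
  =\sum_a\partial_{\psi(a)}\cdot I_N\bigl((*\frown n^a)\,G^t\bigr).
\]
The integration glues the leg $n^a$ to a component having a vertex. So the
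last integral is an allowed diagram times $I_NG^t$, and $I_NG^t$ is a
homotopy.
\end{proof}

\section{The Invariance Proof}\label{s:inv}

\subsection{Manifolds and their presentations.}\label{ss:pres}
We cap off boundary spheres, which changes nothing. The boundary components
$\partial_1M,\dots,\partial_rM$ carry standard symplectic systems of curves
$(\alpha_e,\beta_e)$, $e\in E_j$. Let $H=H_1(M;\QQ)$. The kernel of
$H_1(\partial M;\QQ)\to H$ is Lagrangian, and every Lagrangian is transverse
to some coordinate Lagrangian. So after replacing some pairs
$(\alpha_e,\beta_e)$ by $(\beta_e,-\alpha_e)$, we may assume that
\emph{the $\alpha_e$ are linearly independent in $H$}. We fix such a choice.
It serves for all the manifolds obtained from $M$ by the surgeries considered
below, since these preserve the map $H_1(\partial M)\to H$.

Now $\beta_e=\sum_f\ell_{ef}\alpha_f$ in $H$, for a symmetric matrix $\ell$.
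The \emph{frame of $M$} has underlying space $U=H^*=H^1(M;\QQ)$. Its quadratic
is $\sum\ell_{ef}\,\alpha_e\frown\alpha_f$, its distinguished subspace is the
annihilator $K$ of the $\alpha_e$, and $x_e=\alpha_e$. For closed $M$ we have
$Q=0$ and $K=U$.

A \emph{presentation} is a framed oriented bottom tangle $T$ in a homology
cube, with arcs indexed by a set $X=E\sqcup L$. The two ends of each arc are
adjacent on the bottom face. The \emph{blocks} of $T$ are the $E_j$ and the
singletons $\{s\}$, $s\in L$. The arcs of a block are consecutive and have a
fixed parenthesization. The blocks are ordered and parenthesized in any way.

The bottom of the exterior of $T$ is a surface $\Sigma$ of genus $|X|$ with
one boundary component. It carries meridians $\alpha_x$, longitudes $\beta_x$,
and a curve $\delta_j$ enclosing the handles of each $E_j$. Attach 2-handles
along all $\beta_s$ ($s\in L$) and all $\delta_j$, and cap off the resulting
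sphere. This gives the manifold $M(T)$.

Equivalently, attach a coupon to the ends of each block. This gives the
\emph{closure} of $T$, which consists of a framed link $L$ and $r$ ribbon
graphs. Then $M(T)$ is obtained by doing surgery on the link and removing
neighborhoods of the graphs. By the Lickorish--Wallace theorem, every $M$ has
a presentation in the standard cube.

The frame of $T$ has $V=\QQ^X$ and $S=\QQ^L$. The form $\Lambda$ is the
linking matrix, and the coordinates are the meridians. We have
$H=V^*/\Lambda S$, so $S^\perp=H^1(M;\QQ)$. The combinations of the $\alpha_e$
that vanish in $H$ are the $\Lambda k$ with $k\in K$. So the frame of $T$ is
transverse exactly when the $\alpha_e$ are independent. Its reduced frame is
then the frame of $M$.

We use the Kontsevich--LMO invariant $Z$ of parenthesized tangles in homology
cubes (\cite[\S3]{CHM}, following~\cite[\S5.1]{A2}). It is functorial and
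group-like. It is compatible with deleting strands and with cabling the
strands of a braid. After the PBW isomorphism, $Z(T)\in\cG(V)$. Put
\[ \Zc(T)=\kappa_+^{-\sigma_+}\kappa_-^{-\sigma_-}\;\nu_L\ap Z(T). \]
Here $\nu_L\in\exp\fl$ inserts on each strand of $L$ the central element that
turns $Z$ into the surgery-normalized invariant of the closed component. In
the conventions of~\cite{CHM} this element is $\nu^2$. The $\kappa_\pm$ are
the pre-normalized \AA rhus integrals of the $\pm1$-framed unknots, and
$(\sigma_+,\sigma_-)$ is the signature of $\Lambda|_S$.

Suppose that $J\subset L$ has a unimodular linking matrix. Surgery on the
closure of $J$ turns the remaining arcs into a presentation $T/J$ in another
homology cube, and
\begin{equation}\label{e:absorb}
  \Zc(T/J)=I_{\QQ^J}\Zc(T).
\end{equation}
This is the definition of $Z$ in a homology cube, combined with Fubini's
theorem and the additivity of signatures. The cited invariance of $Z$ says
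that the left side depends only on the tangle $T/J$.

\begin{definition}
$\Aa(T)$ is the $\exp\fh$-orbit of $I_N\Zc(T)$.
\end{definition}

By proposition~\ref{p:red} this does not depend on $N$. Choosing
$N\supset\QQ^J$ in~\eqref{e:absorb} gives
\begin{equation}\label{e:absorb2}
  \Aa(T/J)=\Aa(T).
\end{equation}

\subsection{$\Aa$ depends only on the closure.}
The next lemma plays the role of the cyclic invariance lemma of~\cite{A2};
compare also the wrapping moves of~\cite{GK}.

\begin{lemma}\label{l:feet}
If two presentations $T,T'$ in the standard cube have isotopic closures, then
$\Zc(T)$ and $\Zc(T')$ are homotopic.
\end{lemma}

\begin{proof}
A presentation is recovered from its closure by pulling each coupon down to
the bottom face along a framed arc, its \emph{tail}. By general position, two
systems of tails are related by isotopies and by moves of two kinds.
\begin{enumerate}
\item Compose at the bottom with a parenthesized framed braid whose strands
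  are the cables of the blocks.
\item Pass a cable through a single strand.
\end{enumerate}
In (2), drag the strand down along the cable, so that it forms a finger
reaching the bottom to the right of all the blocks. Then $T$ is a tangle
$\widetilde T$ followed by a cup that closes the finger. The tangle $T'$ is
the same, with a braid inserted above the cup in which one strand of the
finger circles the cable. Move (1) has the same form, without the finger.

In both cases the inserted braid is the cabling of a braid with one strand
$a_b$ for each block $b$. Deleting the strands $a_b$ leaves a trivial braid.
Compose the invariants of the pieces without cabling, keeping the $a_b$ as
separate strands, and insert the normalizing factors of $\Zc$. This gives a
Gaussian $\widetilde G$ in the variables $X\sqcup\{a_b\}$ with
$\widetilde G|_{a=0}=\Zc(T)$.

Cabling attaches each leg on $a_b$ to both ends of each arc of $b$, with
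opposite signs. This is the adjoint action. It commutes with the PBW map and
with the central factors, and it is given by
$\mu_b=\sum_{x\in b}\Y(*,x,\partial_x)$. The PBW map on $a_b$ averages over the
orders of the legs. Therefore $\Zc(T')=G_1$, where
\[
  G_t=\Bigl(\exp\Bigl(t\sum_b\pm\mu_b\cdot(*\frown\partial_{a_b})\Bigr)
  \ap\widetilde G\Bigr)\Big|_{a=0}.
\]
By~\eqref{e:sigma}, $\dot G_t=\sum_b\mu_b\cdot(D_{b,t}G_t)$ with $D_{b,t}$
connected. For singleton blocks apply~\eqref{e:tad}. So $G_t$ is a homotopy
starting at $\Zc(T)$.
\end{proof}

\subsection{$\Aa$ and the Kirby moves.}
\begin{proof}[Proof of theorem~\ref{t:inv}]
Every homology cube is obtained from the standard one by surgery on a link
with unimodular linking matrix. So by~\eqref{e:absorb2} it is enough to
consider presentations in the standard cube. By lemma~\ref{l:feet} we may work
with their closures.

Any orientation-preserving diffeomorphism between manifolds obtained by
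surgery on $S^3$ is realized, up to isotopy, by blow-ups and blow-downs of
$\pm1$-framed unknots (\cite{Ki,FR}; see~\cite[\S5.3]{GS}). Extend a
diffeomorphism $M(T)\to M(T')$ over the removed handlebodies and apply this
theorem. Then follow the ribbon graphs through the final isotopy. In general
position they cross the cores of the surgery tori finitely often, and each
crossing is a slide of an edge over a component of $L$. So there are three
moves to check.

\emph{Blowing down.} If $s\in L$ is a $\pm1$-framed unknot, then $T/\{s\}$ is
a presentation in the standard cube whose closure is the blown-down one.
Apply~\eqref{e:absorb2}.

\emph{Sliding over $s\in L$.} Blow up meridians of $s$ until its framing is
$\pm1$, and choose tails that miss the band of the slide. The tangles
$T/\{s\}$ before and after the slide are then isotopic in the same homology
cube. Apply~\eqref{e:absorb2} again.

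\emph{Reversing the orientation of $s\in L$.} Make the framing $\pm1$ in the
same way. The tangle $T/\{s\}$ does not depend on the orientation of $s$.

In each step $U$ is identified with $H^1$ by evaluation on meridians, so the
identifications used are those induced by the diffeomorphisms. Finally, for a
rational homology sphere $U=0$ and $\fh=0$, and the definition is that
of~\cite{A2}.
\end{proof}

\section{The Universality of the Extended Integral}\label{s:univ}

\subsection{What is to be proved?}\label{ss:what}
A \emph{$Y$-link} is a disjoint union of $Y$-claspers~\cite{Ha,GGP}. An
\emph{$O$-link}, called admissible in~\cite{CM}, is a link whose components are
null-homologous and $\pm1$-framed and have pairwise linking numbers zero.
Surgery on either kind of link preserves the boundary and induces a canonical
isomorphism on $H_1$. So it takes marked manifolds to marked manifolds.

Let $\bu$ stand for $Y$ or $O$. Let $\cS^\bu(M)$ be the class of $M$ under
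$\bu$-surgeries. Let $\cF^\bu_n\subset\QQ\,\cS^\bu(M)$ be spanned by the sums
\[ [M',J]=\sum_{J'\subset J}(-1)^{|J'|}M'_{J'}, \]
where $M'\in\cS^\bu(M)$ and $J$ is a $\bu$-link in $M'$ with $n$ components.
An invariant is of \emph{type $\le n$} if it vanishes on $\cF^\bu_{n+1}$. Put
$\operatorname{gr}^\bu_n=\cF^\bu_n/\cF^\bu_{n+1}$.

Fix a presentation $T_0$ of $M$ in the standard cube, and a complement $N$.
Let $\tau$ be the degree 1 part of $\log I_N\Zc(T_0)$. The diagrammatic data
of the two theories are as follows.
\[
\begin{array}{c|c|c|c|c|c}
\bu&\cP^\bu&\fp^\bu&\fl^\bu&\tau^\bu&\text{weight}\\\hline
Y&\cP&\fp&\fl&0&\text{number of trivalent vertices}\\
O&\text{no tripod components}&\fp_{\ge2}&\fl_{\ge2}&\tau&
 \text{number of internal edges}
\end{array}
\]
Weight is a grading of $\cP^\bu$ with finite-dimensional pieces.

\begin{definition}
The \emph{slice} is $\tau^\bu+\fp^\bu(U)\subset\cG(U)$. A \emph{polynomial of
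weight $\le n$} on it is a function
$\varphi(W)=\lambda(e^{W-\tau^\bu})$, where $\lambda$ is a linear functional on
$\cP^\bu(U)$ that vanishes in weights $>n$. It is \emph{invariant} if it takes
equal values at homotopic points of the slice.
\end{definition}

We will see that $\Aa(M')$ meets the slice for every $M'\in\cS^\bu(M)$. So
$\varphi\circ\Aa$ is defined, and theorem~\ref{t:univ} has a meaning.

\subsection{Homology cylinders.}
Let $\cC$ be the monoid of homology cylinders over $\Sigma$ that act trivially
on homology. It acts on presentations: $C\circ T$ is obtained by gluing $C$
below the exterior of $T$. Identify $H_1(\Sigma;\QQ)$ with $V^*\oplus V$ by
$\alpha_x\mapsto x$ and $\beta_x\mapsto\partial_x$. Recall that
$Y_k$-equivalence is generated by surgeries on connected graph claspers of
degree $k$. We use the following known facts (\cite{Ha,GGP},
\cite[\S\S4,7,8]{CHM}, \cite[\S\S1,2]{HM}).

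\begin{enumerate}
\item[(C1)] All elements of $\cC$ are $Y_1$-equivalent. For each $d$, the
  quotient $\Gamma=\cC/Y_{d+1}$ is a finitely generated nilpotent group. The
  classes $Y_k$-equivalent to the identity form a central series $\Gamma_k$.
\item[(C2)] The LMO functor gives a homomorphism $Z:\cC\to\exp\fl$ with
  $Z(C\circ T)=Z(C)\ap Z(T)$. This still holds if $T$ has further strands on
  which $C$ does not act. The degree $k$ part of $Z$ has $Y$-type $\le k$, and
  it induces $(\Gamma_k/\Gamma_{k+1})\otimes\QQ\cong\fl_k$ for $k\le d$. So
  $Z:\Gamma\to\exp(\fl/\fl_{>d})$ has finite kernel and is the Malcev
  completion.
\item[(C3)] Let $C$ be obtained from the trivial cylinder by surgery on a
  connected graph clasper of degree $k$ whose leaves lie in distinct horizontal
  slices. Then $1-C\in\cF^Y_k$, and $Z(C)=1\pm D+(\text{degree}>k)$. Here $D$
  is the operator with the shape of the clasper, its legs colored by the
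  homology classes of the leaves and acting in order from top to bottom.
\item[(C4)] Surgery on a connected graph clasper is trivial if one of its
  leaves bounds a disc that respects the framing and misses the rest of the
  clasper.
\item[(C5)] On the Torelli group, the degree 1 part of $Z$ is the first
  Johnson homomorphism, up to sign.
\item[(C6)] Two bottom tangles with the same linking matrix have
  $Y_1$-equivalent exteriors.
\end{enumerate}

Put $\Zc(C)=\nu_LZ(C)\nu_L^{-1}$, so that $\Zc(C\circ T)=\Zc(C)\ap\Zc(T)$.
Conjugation does not change leading terms, so (C2), (C3) and (C5) also hold
for $\Zc$.

We need two special tangles. The first is a tangle $T_\Lambda$ with the same
linking matrix as $T_0$ whose exterior is a handlebody. To get one, compose
the trivial bottom tangle with a suitable framed pure braid. Claspers in a
handlebody can be pushed into a collar of $\Sigma$. So by (C6),
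$T_0=C_0\circ T_\Lambda$ for some $C_0\in\cC$. We write
$M_C=M(C\circ T_\Lambda)$, marked through $H_1(\Sigma)$.

The second is a \emph{test tangle} $T^+$. Its strands are $X\sqcup X'$, where
$X'$ is a copy of $X$ forming one new boundary block. Its linking matrix has
$\Lambda_{ss}=1$ for $s\in L$, $\Lambda_{xx'}=\Lambda_{x'x}=1$ for $x\in X$,
and all other entries zero. Its frame is transverse, since $K=0$. For every
Gaussian $G$ with this covariance,
\begin{equation}\label{e:test}
\begin{minipage}{0.8\textwidth}
$\sigma_G$ is a filtered isomorphism from the connected operators on $V$ to
the connected diagrams on $V\oplus V'$, with or without a star.
\end{minipage}
\end{equation}
Indeed, up to terms of higher degree or with fewer legs, $\sigma_G$ replaces
$\partial_x$ by $x'$ plus an element of $V^*$. In particular $\exp\fl(V)$ acts
freely on these Gaussians.

\begin{lemma}\label{l:collar}
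Every $\bu$-link in $M_C$ is isotopic to a $\bu$-link in $C$.
\end{lemma}

\begin{proof}
$M_C$ is obtained from $C$ by attaching 2-handles and 3-handles, so any link
or clasper can be pushed into $C$. The kernel of $H_1(C)\to H_1(M_C)$ is
generated by the attaching curves. So, by sliding over the 2-handles, we can
make each component of an $O$-link null-homologous in $C$. Seifert surfaces in
$C$ then compute the linking numbers and the framings.
\end{proof}

Consequently $C\mapsto M_C$ maps the $\bu$-class of $C_0$ onto $\cS^\bu(M)$,
and maps $\cF^\bu_n$ onto $\cF^\bu_n$. Note also that stacking cylinders gives
$\cF^\bu_m\cF^\bu_n\subset\cF^\bu_{m+n}$.

\subsection{Locality and realization.}
The next lemma adapts the comparison of filtrations in~\cite{GGP}. The one
after it adapts the locality argument of~\cite{Le,A2}.

\begin{lemma}\label{l:edge}
Let $\Theta$ be a connected graph clasper with $m\ge1$ internal edges in a
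manifold $M'$. Then $M'_\Theta$ is $O$-equivalent to $M'$, and
$M'_\Theta-M'\in\cF^O_m$.
\end{lemma}

\begin{proof}
Replace each internal edge by a Hopf pair of leaves. This turns $\Theta$ into
a $Y$-link with the same surgery. A Hopf pair can be unclasped, keeping the
framings, by surgery on a small $\pm1$-framed unlink of three circles: one
around both strands and one around each. Since $Y$-surgery preserves homology
and linking numbers, these $3m$ circles form an $O$-link in $M'_\Theta$.

Let $c_i$ denote surgery on the $i$th triple. After any non-empty set of the
$c_i$, every component of the cut clasper has a trivial leaf. By (C4) the
manifold is then $M'$. Hence
\[ M'_\Theta-M'=\prod_{i=1}^m(1-c_i)\,M'_\Theta . \]
Expanding each factor as $1-abc=(1-a)+a(1-b)+ab(1-c)$ shows that the right side
is in $\cF^O_m$.
\end{proof}

\begin{lemma}\label{l:local}
Let $J$ be an $O$-link with $n$ components in the exterior of a presentation
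$T$, and let $\Zc(T)=e^{Q/2+W}$. Surgery on $J$ does not change $W_1$, and
$e^{-Q/2-W_1}\Zc([T,J])$ is a series of diagrams in $\cP^O(V)$ with at least
$n$ internal edges.
\end{lemma}

\begin{proof}
Add $J$ to $T$ as new surgery strands. They have no linking with each other
or with $T$. So the logarithm of the strutless part of $\Zc(T\cup J)$ has the
form $W+\sum_{\emptyset\ne I\subset J}w_I$. Here $w_I$ collects the connected
terms that have legs on exactly the components $I$ of $J$. We include in
$w_{\{i\}}$ the new normalization term $-\log\kappa_\pm$, and we say that $w_I$
\emph{touches} $I$. For a sublink $J'$, the same formula holds with
$I\subset J'$.

By~\eqref{e:absorb}, surgery on $J'$ glues the $i$-legs to each other in pairs,
for each $i\in J'$. Every resulting component other than those of $W$ has an
internal edge, so $W_1$ is unchanged. In the alternating sum over $J'$, only
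the terms touching every $i\in J$ survive. In such a term each $i$ contributes
a glued edge of its own, or a closed component of its own.
\end{proof}

For $C$ in the $\bu$-class of $C_0$, put
\[ z(C)=e^{-Q'/2-\tau^\bu}\,I_N\Zc(C\circ T_\Lambda). \]

\begin{proposition}\label{p:z}
\begin{enumerate}
\item $z$ takes values in $\cP^\bu(U)$, and it maps $\cF^\bu_n$ into
  weights $\ge n$.
\item If $D\in\cP^\bu(U)$ is a diagram of weight $n$, there is an element
  $b\in\cF^\bu_n$ with $z(b)=D+(\text{terms of higher degree})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $Y$ this follows from (C2). For $O$ use lemma~\ref{l:local}. The
tripods of $W_1$ whose legs all vanish on $N$ give the factor $e^\tau$. The
others acquire an internal edge under $I_N$, and $I_N$ never removes internal
edges.

(2) Regard $D$ as a diagram on $V$ whose colors vanish on $N$. Expand it into
diagrams of the same shape colored by meridians. For one of these, with
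components $D_1,\dots,D_m$, let $C_i$ be the cylinder given by (C3) for $D_i$.
By (C3) or lemma~\ref{l:edge}, $\prod_i(1-C_i)\,C_0\in\cF^\bu_n$. It acts on
$\Zc(T_\Lambda)$ with leading term $\pm D_1\cdots D_m\,e^{Q/2}$. Take the
corresponding linear combination and apply $I_N$.
\end{proof}

\subsection{Cylinders that do not change the manifold.}
In this subsection and the next we work modulo degree $>d$, for a fixed
$d\ge1$.

Call $C\in\cC$ \emph{null} if attaching the 2-handles along the $\beta_s$ and
$\delta_j$ to the bottom of $C$ gives the same manifold, relative to the
boundary, as for the trivial cylinder. Let $\Gamma'\subset\Gamma$ be generated
by the null cylinders. Let $\Gamma''\subset\Gamma$ be generated by the
cylinders with $C\circ T_\Lambda=T_\Lambda$. Multiplying $C$ by $\Gamma'$ on the
left, or by $\Gamma''$ on the right, does not change the $Y_{d+1}$-class of
$M_C$. Let $\exp\fs$ be the stabilizer of $\Zc(T_\Lambda)$ in $\exp\fl$.

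\begin{proposition}\label{p:lattice}
$\Zc(\Gamma')\subset\exp\fh$, and every element of $\exp\fh$ has a positive
power in $\Zc(\Gamma')$. The same holds for $\Gamma''$ and $\fs$.
\end{proposition}

\begin{proof}
Given a subgroup of a unipotent group over $\QQ$, the elements having a
positive power in it form the exponential of the span of its logarithms
(Malcev). So in each case it suffices to prove the inclusion and to find
enough leading terms.

\emph{The inclusion for $\Gamma'$.} Let $C$ be null, and let $G=\Zc(T^+)$. The
tangles $T^+$ and $C\circ T^+$ present the same marked manifold. By
theorem~\ref{t:inv} and proposition~\ref{p:red}, there is a homotopy $G_t$ from
$G$ to $\Zc(C)\ap G$ in the frame of $T^+$. By~\eqref{e:total}
and~\eqref{e:tad}, the terms of~\eqref{e:hom} involving the constraint of the
new block can be rewritten using the old constraints.

By~\eqref{e:test}, each $D_{\rho,t}$ equals $\sigma_{G_t}(\widehat D_{\rho,t})$
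for an allowed operator $\widehat D_{\rho,t}$ on $V$ alone. This operator is
polynomial in $t$, since the degree-preserving part of $\sigma_{G_t}$ is
constant. So $\dot G_t=A_t\ap G_t$ with $A_t\in\fh(V)$. Hence
$\Zc(C)\ap G=h\ap G$ for some $h\in\exp\fh(V)$. The action is free, so
$\Zc(C)=h$.

\emph{The leading term $\partial_s\cdot D$.} Realize $D$ by a clasper as in
(C3), with the star replaced by a leaf $\beta_s$ in the lowest slice. This leaf
bounds a disc in the 2-handle, so the cylinder is null by (C4). Its leading
term is $\pm\partial_s\cdot D$.

\emph{The leading term $\mu_j\cdot D$, for a strut $D$.} Let $c$ be one of the
curves $\alpha_x,\beta_x$, and let $c'$ be a band sum of $c$ with $\delta_j$.
Let $P_c$ be the mapping cylinder of $t_ct_{c'}^{-1}$, where $t$ denotes a
Dehn twist. Once the 2-handle along $\delta_j$ is attached, $c$ and $c'$
cobound an annulus. Twisting along this annulus shows that $P_c$ is null. By
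Johnson's formula~\cite{Jo}, the first Johnson homomorphism of $P_c$ is
$\pm[c]\wedge\sum_{e\in E_j}\alpha_e\wedge\beta_e$. So by (C5) its degree 1 term
is $\pm\mu_j\cdot(*\frown[c])$.

\emph{The leading term $\mu_j\cdot D$, for $D$ of degree $k\ge1$.} Add a handle
$a$ to $\Sigma$. Let $\eta$ be the cobordism that adds a trivial strand $a$ to
a bottom tangle, and let $\varepsilon$ be the one that deletes the strand $a$,
by a 2-handle along $\alpha_a$. On diagrams, $\eta$ is the inclusion and
$\varepsilon$ sets the variable $a$ to zero.

Over the larger surface let $P=P_{\beta_a}$, as above. Let $B$ be the cylinder
that realizes $D$ with the star replaced by a leaf $\alpha_a$ in the lowest
slice. Then $\varepsilon B=\varepsilon$ by (C4), and $P$ disappears once
$\delta_j$ is filled. So $\varepsilon PB\eta$ and $\varepsilon P\eta$ are null
cylinders over $\Sigma$. Since $\varepsilon(Z(B)-1)=0$, the difference of their
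invariants is
\[ \varepsilon\,(Z(P)-1)(Z(B)-1)\,\eta . \]
The leading terms of the two factors are
$\pm\mu_j\cdot(*\frown\partial_a)$ and $\pm(*\frown a)\cdot D$. To survive
$\varepsilon$, the leg $a$ must be glued to $\partial_a$. So the quotient of the
two cylinders in $\Gamma'$ has leading term $\pm\mu_j\cdot D$, in degree $k+1$.
We have now obtained all the generators of $\fh$.

\emph{The group $\Gamma''$.} The inclusion $\Zc(\Gamma'')\subset\exp\fs$ is
clear. The classes of the curves in $\Sigma$ that bound discs in the exterior
of $T_\Lambda$ span a complement of $V^*$ in $V^*\oplus V$. By (C4), a clasper
whose top leaf is such a curve gives an element of $\Gamma''$. Reordering the
legs of a connected operator changes it by operators with fewer legs. So the
leading terms of these claspers, together with $\fp$, span $\fl$. Thus the
logarithms of $\Zc(\Gamma'')$ span a subspace of $\fs$ of codimension at most
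$\dim\fp$ in $\fl$. But $\fs\cap\fp=0$, so this subspace is all of $\fs$.
\end{proof}

\subsection{$\Aa$ is universal.}
We need one more standard fact~\cite[Appendix~A]{Qu}. If a $\QQ$-valued
function on a finitely generated nilpotent group kills a power of the
augmentation ideal, then it is induced by a unique polynomial on the Malcev
completion.

\begin{proof}[Proof of theorem~\ref{t:univ}]
By lemma~\ref{l:collar} and proposition~\ref{p:z}(1), $\Aa$ meets the slice on
all of $\cS^\bu(M)$. If $\varphi$ is an invariant polynomial given by $\lambda$,
then $\varphi(\Aa(M_C))=\lambda(z(C))$. The same two results show that this has
type $\le n$ when $\varphi$ has weight $\le n$.

Conversely, let $f$ be of type $\le n$, and take $d=n+1$. A connected clasper
of degree $d+1$ has at least $d$ internal edges. So by (C3) or
lemma~\ref{l:edge}, $f$ is constant on $Y_{d+1}$-classes.

\emph{Step 1: $f$ is a polynomial on a coset.} Let $\Gamma^\bu\subset\Gamma$ be
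the image of the cylinders that are $\bu$-equivalent to the identity. Then
$\Gamma^Y=\Gamma$. By lemma~\ref{l:edge}, $\Gamma^O\supset\Gamma_2$. By
lemma~\ref{l:local} applied to $T^+$, and by~\eqref{e:test}, the degree 1 part
of $\Zc$ vanishes on $\Gamma^O$. So the image of $\Gamma^O$ in the abelian group
$\Gamma/\Gamma_2$ is a finite submonoid, hence a subgroup. In both cases
$\Gamma^\bu$ is a normal subgroup with Malcev completion $\exp\fl^\bu$, and the
$\bu$-class of $C_0$ is the coset $\Gamma^\bu C_0$.

If $\gamma_0,\dots,\gamma_n$ are cylinders $\bu$-equivalent to the identity,
then $\prod(1-\gamma_i)C_0\in\cF^\bu_{n+1}$. So there is a unique polynomial $F$
on the coset $\Omega=\exp(\fl^\bu)\,\Zc(C_0)$ such that
\[ f(M_C)=F(\Zc(C)). \]

\emph{Step 2: the symmetry of $F$.} The group $\exp\fh\times\exp\fs$ acts on
$\exp\fl$ by $g\mapsto hgs^{-1}$. Let $\mathsf B$ be the subgroup of pairs with
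$hs^{-1}\in\exp\fl^\bu$. It preserves $\Omega$, and it contains every pair that
takes some point of $\Omega$ into $\Omega$.

By proposition~\ref{p:lattice}, any $(h,s)\in\mathsf B$ has a power of the form
$(\Zc(\gamma'),\Zc(\gamma''))$ with $\gamma'\in\Gamma'$ and
$\gamma''\in\Gamma''$. For $\bu=O$, the element $\gamma'\gamma''^{-1}$ is
torsion in $\Gamma/\Gamma_2$ by (C2). So, passing to a further power, we may
assume in both cases that $\gamma'\gamma''^{-1}\in\Gamma^\bu$. Then
$C\mapsto\gamma'C\gamma''^{-1}$ preserves the coset $\Gamma^\bu C_0$ and the
function $f(M_C)$. By uniqueness this power of $(h,s)$ preserves $F$. The
function $t\mapsto F(h^tgs^{-t})$ is therefore a periodic polynomial, hence
constant. So $F$ is $\mathsf B$-invariant.

\emph{Step 3: $F$ is a function of $\Aa$.} Write $\Zc(T_0)=e^{Q/2+W_0}$. For
$W\in W_0+\fp^\bu(V)$ put
\[ g_W=e^{W-W_0}\,\Zc(C_0)\in\Omega,\qquad\Phi(W)=F(g_W). \]
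Then $g_W\ap\Zc(T_\Lambda)=e^{Q/2+W}$. If $g,g'\in\Omega$ take $\Zc(T_\Lambda)$
to homotopic Gaussians, then $g'=hgs^{-1}$ with $(h,s)\in\mathsf B$, so
$F(g)=F(g')$. Hence $\Phi$ takes equal values at homotopic points, and
$f(M_C)=\Phi(\Zc(C\circ T_\Lambda))$.

By proposition~\ref{p:red} there is an $h_0\in\exp\fh$ taking $\iota I_NW_0$ to
$W_0$. It acts in degree 1 by a translation, so $h_0\iota$ maps the slice into
$W_0+\fp^\bu(V)$. Put $\varphi(W)=\Phi(h_0\iota W)$. This is a polynomial in
finitely many coordinates on the slice. By proposition~\ref{p:red} it is
invariant and $f=\varphi\circ\Aa$.

\emph{Step 4: the weight.} Since $\cP^\bu$ is the completed symmetric algebra
on $\fp^\bu$, we can write $\varphi(W)=\lambda(e^{W-\tau^\bu})$, where $\lambda$
vanishes in large degrees. Suppose $\lambda(D)\ne0$ for some diagram $D$ of
weight $>n$, and choose such a $D$ of maximal degree. By
proposition~\ref{p:z} there is an element $b\in\cF^\bu_{n+1}$ such that
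$z(b)-D$ has higher degree than $D$ and has weight $>n$. Then
$0=f(b)=\lambda(z(b))=\lambda(D)$, a contradiction. So $\varphi$ has weight
$\le n$. The same argument with no restriction on the weight of $D$ shows that
$f=0$ forces $\lambda=0$. This proves uniqueness.
\end{proof}

We now read off the graded quotients. The second statement contains
corollary~\ref{c:closed}.

\begin{corollary}\label{c:gr}
For every marked manifold, $\operatorname{gr}^Y_n$ is the degree $n$ part of
$\cP(U)$ modulo the elements $e^{-Q/2}\rho\cdot(De^{Q/2})$. Here $\rho$ is a
constraint of the frame of $M$, and $D$ is a starred diagram whose starred
component is allowed for $\rho$. If $\partial M$ is connected or empty, the
formulas of corollary~\ref{c:closed} hold, with $\xi$ ranging over $K$.
\end{corollary}

\begin{proof}
In the $Y$ theory, $\varphi$ is invariant exactly when its derivative along
every homotopy vanishes. This says that $\lambda$ kills
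$e^{-Q/2}\rho\cdot(D'G)$ for all allowed connected $D'$ and all Gaussians $G$.
The series $e^W$ span $\cP$ modulo any degree, so this is the stated condition.
The relations are homogeneous in degree. Hence theorem~\ref{t:univ} identifies
the dual of $\operatorname{gr}^Y_n$ with the dual of the stated
finite-dimensional space.

If $\partial M$ is connected, \eqref{e:total} and~\eqref{e:tad} express
$\mu_1$ through the $\partial_\xi$. So in the connected and the closed case only
the $\partial_\xi$ are needed. They commute with $e^{Q/2}$, because
$\xi\in\ker\Lambda$. They do not change $W_1$, because tadpoles vanish. Thus
$\tau$ is an invariant of $M$, and a homotopy that starts in the $O$-slice stays
in it. Invariance now says that $\lambda$ kills
$e^{-\tau}\partial_\xi\cdot(De^\tau)$. Every term of this expression has exactly
one more internal edge than $D$. So these relations are homogeneous in weight,
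and we conclude as before.
\end{proof}

\section{Odds and ends}\label{s:odds}

\subsection{Clasper equivalence up to finite ambiguity.}
\begin{proof}[Proof of theorem~\ref{t:finite}]
Take $d=n$. A clasper in $M_C$ can be pushed into $C$, so the first statement
follows from (C2).

For the second, let $\mathsf B=\exp\fh\times\exp\fs$ and
$\Pi=\Gamma'\times\Gamma''$. By proposition~\ref{p:red}, the truncation of
$\Aa(M_C)$ determines the $\mathsf B$-orbit of $\Zc(C)$. The $\Pi$-orbit of $C$
determines the $Y_{n+1}$-class of $M_C$. So it is enough to prove, by induction
on $k\le n$, that the preimage in $\Gamma/\Gamma_{k+1}$ of a $\mathsf B$-orbit
in $\exp(\fl/\fl_{>k})$ is a finite union of $\Pi$-orbits.

The case $k=0$ is trivial. By induction we need only consider the points of
one coset $\gamma\Gamma_k$, with $\gamma$ in the preimage. Let
$\mathsf B_\gamma$ be the stabilizer of $\Zc(\gamma)$ modulo degree $\ge k$. It
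acts on the central coset $\Zc(\gamma)\exp\fl_k$ by translations, and these form
a subspace $R\subset\fl_k$. For $\zeta\in\Gamma_k/\Gamma_{k+1}$, the point
$\gamma\zeta$ is in the preimage exactly when $\log\Zc(\zeta)\in R$.

By proposition~\ref{p:lattice}, each element of $\mathsf B_\gamma$ has a power
coming from $\Pi$. That power permutes the finite fiber of
$\Gamma/\Gamma_k$ over $\Zc(\gamma)$, so a further power fixes the coset
$\gamma\Gamma_k$. Hence the stabilizer of this coset in $\Pi$ acts on it by a
group of translations whose image spans $R$. Since $\Gamma_k/\Gamma_{k+1}$ is
finitely generated and injects rationally into $\fl_k$, this group has finite
index in $\{\zeta:\log\Zc(\zeta)\in R\}$.
\end{proof}

\subsection{An example.}
Let $M_0=\#^3(S^1\times S^2)$, with basis $x_1,x_2,x_3$ of $H_1$ and dual basis
$\xi_1,\xi_2,\xi_3$. Here $\tau=0$. Let $D$ be the tree with two vertices, each
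carrying the legs $x_1$ and $x_2$. Let $M_m$ be obtained from $M_0$ by surgery
on $m$ copies of a clasper of shape $D$, in disjoint layers. In degrees $\le2$
the representatives of $\Aa(M_m)$ and $\Aa(M_0)$ differ by $\pm mD$. Since
\[ D=\pm\,\partial_{\xi_3}\cdot\bigl(\Y(*,x_1,x_2)\,\Y(x_1,x_2,x_3)\bigr), \]
no rational invariant of $Y$-type $\le2$ separates the $M_m$.

On the other hand, when $\tau=0$ every relation of $O$-weight 1 is a tadpole.
So the coefficient of $D$ is an invariant of $O$-type 1, and the truncations
of the orbits $\Aa(M_m)$ at degree 2 are all different. Hence the $M_m$ lie in
infinitely many $Y_3$-classes, and theorem~\ref{t:finite} would be false with
finite type invariants of $Y$-type $\le n$ in place of $\Aa$. That such
invariants can fail to detect $Y_{n+1}$-equivalence of closed manifolds was
observed by Massuyeau~\cite{Ma1}.

\subsection{Embedded links and unmarked manifolds.}
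If $M$ is the exterior of a framed link in a rational homology sphere, then
$K=0$, each block is a single arc, and $\mu_j$ is the link relation
of~\cite[\S5.2]{A2}. Theorem~\ref{t:univ} then gives universality for homology
spheres with embedded links, for surgeries in the link complement. This case
was set aside in~\cite[\S5.1]{A2}.

An invariant of unmarked closed manifolds is an invariant of marked ones that
is unchanged by re-marking. The automorphisms of $H_1(M;\ZZ)$ that preserve the
class $\cS^\bu(M)$ act on diagrams through their colors, and $\Aa$ is
equivariant. So the graded quotients for unmarked manifolds, which are the ones
considered in~\cite{Ga} and in most of~\cite{CM}, are the coinvariants of the
spaces in corollary~\ref{c:closed} under this group.

\subsection{What is not proved.}
All our results are over $\QQ$. We do not determine the torsion in the graded
quotients, or the finite ambiguity in theorem~\ref{t:finite}. It is natural to
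expect that the effective action of~\cite{CaM} is obtained from $\Aa$ by
applying a weight system, but we do not prove this.

\end{document}
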